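\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\sK{\mathcal K}
\def\sP{\mathcal P}
\def\sQ{\mathcal Q}
\def\sD{\mathcal D}
\def\sU{\mathcal U}
\newcommand{\mb}[1]{\boldsymbol{#1}}
\newcommand{\racg}{\mathit{RC}}
\newcommand{\raag}{\mathit{RA}}
\newcommand{\bt}{b^{(2)}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}
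\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Pc}{Pc}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\cc}{cc}

\begin{document}

\title{On the first $L^2$-Betti number of a Coxeter group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20F55, 20F65, 20J05, 57M07}

\keywords{Coxeter group, graph product, commutator subgroup, $L^2$-Betti number, virtual fibring}

\begin{abstract}
We prove a combinatorial formula for the first $L^2$-Betti number of an arbitrary Coxeter group, and extend it to graph products. As a consequence, we determine which Coxeter groups virtually map onto $\Z$ with finitely generated kernel, and confirm a conjecture of Davis and Okun on flag triangulations of surfaces.
\end{abstract}

\maketitle

\section{Introduction}
The \emph{right-angled Coxeter group} of a graph $\Gamma$ on the set $[m]=\{1,\ldots,m\}$ is generated by involutions $g_1,\ldots,g_m$, two of which are required to commute when the corresponding vertices are adjacent. We denote it by $\racg_\sK$, where $\sK$ is the complex of cliques of~$\Gamma$. These groups belong to two larger classes. Allowing the products $g_ig_j$ to have arbitrary orders gives general \emph{Coxeter groups}, and placing arbitrary groups $G_1,\ldots,G_m$ at the vertices gives \emph{graph products} $\mb G^\sK$.

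The commutator subgroup $\racg'_\sK$ has index $2^m$, and its classifying space is the polyhedral product $(D^1,S^0)^\sK$. Panov and Veryovkin~\cite{pa-ve16,pa-ve19} used such models to find minimal generating sets for $\racg'_\sK$ and, more generally, for $\Ker(\mb G^\sK\to\prod G_i)$. In particular,
\[
  \rank\racg'_\sK=\sum_{\varnothing\ne J\subset[m]}(\cc(\sK_J)-1),
\]
where $\rank$ is the least number of generators and $\cc(\sK_J)$ counts the components of the full subcomplex on~$J$. It is natural to ask how many generators are needed for the deeper subgroups of finite index. For an infinite Coxeter group $W$ the asymptotic answer is the first $L^2$-Betti number:
\begin{equation}\label{rankgrad}
  \inf_{[W:H]<\infty}\frac{\rank H-1}{[W:H]}=\bt_1(W).
\end{equation}
By a theorem of Kielak~\cite{kiel20}, this number is zero precisely when $W$ \emph{virtually fibres}, that is, when a subgroup of finite index maps onto $\Z$ with finitely generated kernel. The problem is therefore to read $\bt_1(W)$ from the defining graph.

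The $L^2$-Betti numbers are known for right-angled Artin groups~\cite{da-le03}, for graph products of infinite groups~\cite{da-ok12}, and for graph products of sufficiently large finite groups~\cite{d-d-j-o07}. For Coxeter groups, as far as we know, even $\bt_1$ has been found only in special cases. Davis and Okun~\cite{da-ok01} treated $\racg_\sK$ when $\sK$ is planar or is a sphere of dimension at most~$3$, and conjectured the answer for surfaces of higher genus. Jankiewicz, Norin and Wise~\cite{j-n-w21} gave a sufficient condition for $\racg_\sK$ to virtually fibre. The work of Jaikin-Zapirain and Linton~\cite{ja-li25} and of Fisher and S\'anchez-Peralta~\cite{fi-sa26} on coherence covers the two-dimensional Coxeter groups with $\bt_2=0$.

In this paper we solve the problem for all Coxeter groups. Here is the answer in the right-angled case. For $S\subset[m]$ put
\[
  \chi(S)=\sum_{I\in\sK_S}\bigl(-\tfrac12\bigr)^{|I|}.
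\]
Let $\sP$ be a family of non-cliques, any two of which intersect in a clique. Call it \emph{admissible} if every non-clique $S$ not contained in a member of $\sP$ satisfies
\[
  \chi(S)<\sum_{J\in\sP,\;J\cap S\notin\sK}\chi(J\cap S).
\]
If $\Gamma$ is not complete, then
\[
  \bt_1(\racg_\sK)=\max_{\sP\text{ admissible}}\;\sum_{J\in\sP}\chi(J)-\chi([m]),
\]
and $\racg_\sK$ virtually fibres if and only if $\{[m]\}$ is the only admissible family.

Several ideas in the proof come from earlier work. Cocycles with values in affiliated operators are used as in Peterson and Thom~\cite{pe-th11}. Kielak's method was applied to groups with nonzero $L^2$-homology in~\cite{fish26,fi-sa26}. Our Theorem~\ref{dichotomy} continues this line for group pairs, whose $L^2$-homology is also studied in~\cite{j-l-s25}; it is close in spirit to Linton's structure theorem for mapping tori of free groups~\cite{lint25}. The form of the answer is modelled on the Lov\'asz--Yemini formula for the degrees of freedom of a plane framework~\cite{lo-ye82} and on Caprace's criterion for relative hyperbolicity~\cite{capr09}.

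Section~\ref{secprelim} collects the facts we need about Coxeter groups and $L^2$-homology. In Section~\ref{seckernel} we study free decompositions of kernels of maps to~$\Z$. The formula is stated and proved in Section~\ref{secmain} (Theorem~\ref{main}). In Section~\ref{secfibre} we deduce the fibring criterion and the conjecture of Davis and Okun. We also show that $\racg_\sK$ virtually fibres for every $8$-connected graph without triangles, and that $8$ is best possible. Section~\ref{secgp} deals with graph products.

\section{Preliminaries}\label{secprelim}
All simplicial complexes contain the empty face, and their homology is taken with rational coefficients. We write $\sK_S$ for the full subcomplex of $\sK$ on $S\subset[m]$. A \emph{non-face} is a subset of $[m]$ which is not in~$\sK$.

\begin{definition}
A \emph{Coxeter group} is a group
\[
  W=\langle g_1,\ldots,g_m\mid g_i^2=1,\;(g_ig_j)^{m_{ij}}=1\text{ for }i<j\rangle,
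  \qquad m_{ij}\in\{2,3,\ldots,\infty\}.
\]
For $S\subset[m]$, let $W_S$ be the subgroup generated by the $g_i$ with $i\in S$. The \emph{nerve} of $W$ is the simplicial complex $\sK=\{I\subset[m]\colon W_I\text{ is finite}\}$.
\end{definition}

Conjugates of the groups $W_S$ are called \emph{parabolic}. Each subgroup $Q\subset W$ lies in a smallest parabolic subgroup $\Pc(Q)$. We denote by $S^\perp$ the set of those $i\notin S$ for which $W_{\{i\}}$ commutes with~$W_S$.

The \emph{Davis complex} $\Sigma$ is a cubical $W$-complex with one orbit of cubes $[I,I']$ for each pair $I\subset I'\in\sK$. The cube $[I,I']$ has stabiliser $W_I$, and its facets are $[I\cup\{i\},I']$ and $[I,I'\setminus\{i\}]$ for $i\in I'\setminus I$. This complex is contractible~\cite{davi08}. Hence the rational Euler characteristic of $W_S$ is
\begin{equation}\label{chi}
  \chi(S)=\sum_{I\subset I'\in\sK_S}\frac{(-1)^{|I'\setminus I|}}{|W_I|}.
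\end{equation}
For $W=\racg_\sK$ this is the number defined in the introduction.

A group $A$ is \emph{RFRS} if it has a descending chain of normal subgroups of finite index $A=A_0\supset A_1\supset\cdots$ with trivial intersection, such that $A_{k+1}$ contains the kernel of $A_k\to H_1(A_k;\Q)$. Such groups are torsion-free.

Apart from the Davis complex, we use only the following properties of~$W$.

\begin{proposition}\label{props}
Let $W$ be a Coxeter group.
\begin{itemize}
\item[(a)] $W$ has a normal RFRS subgroup $A$ of finite index.
\item[(b)] Let $w$ be a shortest element of $W_SwW_J$, and suppose that $W_S\cap wW_Jw^{-1}$ is infinite. Then this intersection has a subgroup $W_U$ of finite index, where $U\subset S\cap J$ and $w\in W_{U^\perp}$.
\item[(c)] There is a collection of $A$-trees, with a subgroup $R_e\subset W$ assigned to each edge $e$, having two properties. First, $R_e$ centralises the stabiliser of $e$ in~$A$. Second, for any subgroup $Q\subset A$, the groups $R_e$ with $e$ on the axis of a hyperbolic element of $Q$ generate a subgroup of finite index in $\Pc(Q)$.
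\item[(d)] There is a nonzero $\Q W$-module $E$ whose coinvariants with respect to each $W_{\{i\}}$ are zero.
\end{itemize}
\end{proposition}

\begin{proof}
Statement (a) follows from~\cite{ha-wi10} and~\cite{agol08}. For (d), take the sign representation.

In (b), Kilmoyer's theorem~\cite[Lemma~2.25]{ab-br08} says that the intersection is $W_V$, where $V\subset S$ indexes the simple roots taken by $w^{-1}$ to simple roots indexed by~$J$. Let $U$ be the union of the infinite irreducible components of~$V$. Since $w^{-1}$ takes the simple roots of $U$ to simple roots, Deodhar's theorem (see~\cite[\S3.1]{kram09}) gives $w\in W_{U^\perp}$. Hence $U\subset J$.

For (c), let $r$ be a reflection and $g\in A$. If the walls of $r$ and $grg^{-1}$ in $\Sigma$ meet, then $grg^{-1}r\in A$ has finite order, so the walls coincide. Thus each $A$-orbit of walls has a dual tree, which we subdivide to avoid inversions. Let $R_e$ be generated by the reflection in the wall corresponding to~$e$. The first property is clear. The walls on the axes of $g$ are those bounding a half-space $\alpha$ with $g^n\alpha\subsetneq\alpha$ for some~$n$. Caprace and Marquis~\cite[Lemma~2.7 and Corollary~2.17]{ca-ma13} proved that the reflections in these walls generate a subgroup of finite index in $\Pc(\langle g\rangle)$, and that every subgroup $Q$ contains an element $g$ for which $\Pc(\langle g\rangle)$ has finite index in $\Pc(Q)$. This gives the second property.
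\end{proof}

In the rest of this section and in the next one, $W$ may be any infinite finitely generated group with a normal RFRS subgroup $A$ of finite index.

For $H\subset W$, let $\sD_H$ be the division closure of $\Q H$ in the algebra $\sU(W)$ of affiliated operators, and put $\sD=\sD_W$. RFRS groups satisfy the Atiyah conjecture, which has the following standard consequences (see~\cite[Chapter~10]{luck02} and~\cite{kiel20}). The ring $\sD_H$ is a skew field for $H\subset A$, and $\sD$ is semisimple. If we set $\dim M=\dim_{\sD_A}M/[W:A]$ for a $\sD$-module $M$, then
\[
  \bt_i(H)=\dim H_i(H;\sD)\quad\text{for every }H\subset W.
\]
For $L\subset H\subset A$, the multiplication map
\begin{equation}\label{linnell}
  \sD_L\otimes_{\Q L}\Q H\longrightarrow\sD_H
\end{equation}
is injective. It is bijective if $L$ has finite index in~$H$. If $L$ is normal in $H$ and $H/L\cong\Z$, it is the embedding of an Ore domain in its skew field of fractions.

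\begin{theorem}[{Kielak~\cite[Theorems~5.2 and~5.3]{kiel20}}]\label{kielak}\
\begin{itemize}
\item[(a)] $W$ virtually fibres if and only if $\bt_1(W)=0$.
\item[(b)] Let $Y$ be a finitely generated $\Q A$-module with $\sD_A\otimes_{\Q A}Y=0$. Then there are a subgroup $A_1\subset A$ of finite index and an epimorphism $\phi\colon A_1\to\Z$ such that $Y$ is finitely generated over $\Q[\Ker\phi]$.
\end{itemize}
\end{theorem}

Statement (b) appears in~\cite{kiel20} in the following form: a finite free $\Q A$-complex which is acyclic over $\sD_A$ is acyclic over the Novikov rings of $\phi$ and $-\phi$, for suitable $A_1$ and~$\phi$. To obtain our version, note that $Y$ is a quotient of the cokernel of a square matrix invertible over~$\sD_A$. So $Y$ vanishes over both Novikov rings. Let $y_1,\ldots,y_a$ generate $Y$ over $\Q A_1$. By truncating Novikov series, we write each $y_j$ as a combination of elements $gy_k$ with $\phi(g)>0$, and also as a combination of such elements with $\phi(g)<0$. Hence $Y$ is spanned by the $gy_k$ with $|\phi(g)|$ bounded by a constant.

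A \emph{cocycle} on $H\subset W$ is a map $c\colon H\to\sD$ with $c(gh)=c(g)+gc(h)$. It defines an affine action $h\cdot a=ha+c(h)$ on~$\sD$. The cocycle is a coboundary on a subgroup exactly when that subgroup has a fixed point. Since $\sD$ is semisimple, $H^1(H;\sD)$ is dual to $H_1(H;\sD)$. So $\bt_1(H)=0$ means that $H$ has a fixed point for every cocycle.

\begin{lemma}[{cf.~\cite{pe-th11}}]\label{fixed}
Given a cocycle on $H$, an infinite subgroup $H'\subset H$ has at most one fixed point. Such a point is also fixed by the normaliser of $H'$ in $H$, and by every subgroup of $H$ containing $H'$ with finite index.
\end{lemma}

\begin{proof}
There is a nontrivial $h\in H'\cap A$, and $1-h$ is invertible in~$\sD$. This gives uniqueness, and hence the claim about the normaliser. For the last claim, pass to the normal core of~$H'$.
\end{proof}

Let $\Omega$ be an $H$-set with stabilisers $H_\omega$. Put
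\[
  \beta(H,\Omega)=\dim\Coker\Bigl(\bigoplus_{\omega\in\Omega}H_1(H_\omega;\sD)\to H_1(H;\sD)\Bigr),
\]
and let $Z(H,\Omega)$ be the right $\sD$-module of cocycles on $H$ for which every $H_\omega$ has a fixed point. For infinite $H$, duality gives $\dim Z(H,\Omega)=\beta(H,\Omega)+1$. By~\eqref{linnell} and Shapiro's lemma,
\begin{equation}\label{mult}
  \beta(H',\Omega)=[H:H']\,\beta(H,\Omega)\quad\text{if }H'\subset H\subset A\text{ and }[H:H']<\infty.
\end{equation}

A decomposition $H=H_1\star\cdots\star H_n$ of a subgroup $H\subset A$ into nontrivial free factors is \emph{relative} if each $H_\omega$ is conjugate into a factor. In this case
\begin{equation}\label{freeprod}
  Z(H,\Omega)=\bigoplus_{k=1}^n Z(H_k,\Omega),\qquad\text{and so}\quad\dim Z(H,\Omega)\ge n.
\end{equation}
We call $H$ \emph{indecomposable} if it is not cyclic and has no relative decomposition with $n\ge2$. By Bass--Serre theory, an indecomposable group fixes a vertex in any $H$-tree with trivial edge stabilisers in which each $H_\omega$ fixes a vertex.

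\section{Free decompositions for the kernel of a map to $\Z$}\label{seckernel}

\begin{theorem}\label{dichotomy}
Let $\Omega$ be a nonempty $W$-set with finitely many orbits, such that no nontrivial element of $A$ fixes two points. Let $\varDelta$ be the kernel of the augmentation $\Q\Omega\to\Q$. Then at least one of the following holds:
\begin{itemize}
\item[(a)] there is a noncyclic subgroup $Q\subset A$ which fixes no point of $\Omega$ and has $\beta(Q,\Omega)=0$;
\item[(b)] $\Tor_1^{\Q W}(\sD,\varDelta)=0$, and $\Tor_i^{\Q W}(M,\varDelta)=0$ for all $i\ge2$ and all modules~$M$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose a connected oriented $A$-graph $X$ with vertex set $\Omega$ whose edges form finitely many free orbits. The boundaries of representatives of these orbits generate $\varDelta$ over~$\Q A$. Select $r$ of the representatives whose boundaries form a basis of $\sD_A\otimes_{\Q A}\varDelta$. Let $X'\subset X$ consist of all vertices and of these $r$ orbits of edges.

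The module $Y=\widetilde H_0(X')=\varDelta/\partial C_1(X')$ is finitely generated, and $\sD_A\otimes_{\Q A}Y=0$. Theorem~\ref{kielak}~(b) provides $\phi\colon A_1\to\Z$ such that $Y$ is finitely generated over $\Q L$, where $L=\Ker\phi$. Since $Y$ is spanned by boundaries of edges of $X$, we can add finitely many $L$-orbits of edges to $X'$, say $s$ of them, and obtain a connected $L$-graph~$X''$.

\smallskip

\emph{Circuits of $X''$.} The $\sD_L$-vector space $\sD_L\otimes_{\Q L}C_1(X'')$ has a basis indexed by the $L$-orbits of edges. Consider the boundary map
\[
  \sD_L\otimes_{\Q L}C_1(X'')\longrightarrow\sD_A\otimes_{\Q A}\varDelta\cong\sD_A^{\,r}.
\]
Its restriction to $\sD_L\otimes_{\Q L}C_1(X')$ is a sum of $r$ copies of the injection~\eqref{linnell}. So its kernel has dimension at most $s$, and therefore involves only finitely many basis vectors. An embedded circuit of $X''$ gives an element of this kernel. As $L$ acts freely on edges, this element has a nonzero coordinate at the orbit of each edge of the circuit. Hence only finitely many $L$-orbits of edges lie on circuits.

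Remove from $X''$ all edges which lie on no circuit, and call the remaining components \emph{blocks}. Contracting the blocks in $X''$ gives an $L$-tree with trivial edge stabilisers. So $L$ is a free product of a free group and of stabilisers of blocks, one from each orbit. All but finitely many of these blocks are single points of~$\Omega$.

\smallskip

\emph{Stabilisers of blocks.} Let $C$ be a block with nontrivial stabiliser $B\subset L$. It has a finite number $N$ of $B$-orbits of edges. For each $c\in Z(B,\Omega)$ there is a map $f$ from the vertices of $C$ to $\sD$ with $f(b\omega)=bf(\omega)+c(b)$. The pair $(c,f)$ is determined by the value of $f$ at one vertex and its increments along $N$ edges representing the orbits. Hence
\begin{equation}\label{bound}
  \dim Z(B,\Omega)\le N+1.
\end{equation}
By~\eqref{freeprod}, $B$ has a relative decomposition with the largest possible number of factors, and each factor also satisfies~\eqref{bound}. Each factor is cyclic or indecomposable. A factor which fixes a point $\omega$ equals $L_\omega$. A cyclic factor which fixes no point acts freely on $\Omega$, because its generator would preserve the unique fixed point of a nontrivial power.

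Refining in this way the stabilisers of the finitely many blocks which are not points, we obtain
\begin{equation}\label{decomp}
  L=B_1\star\cdots\star B_p\star\bigl(\mathop{\star}_{\lambda}L_{\omega_\lambda}\bigr)\star F.
\end{equation}
Here $F$ is free and the groups $L_{\omega_\lambda}$ are nontrivial. Each $B_k$ is indecomposable, fixes no point of $\Omega$, and has $\dim Z(B_k,\Omega)<\infty$. Every nontrivial $L_\omega$ is conjugate into some $B_k$ or some~$L_{\omega_\lambda}$.

\smallskip

\emph{Case $p>0$.} Consider the Bass--Serre tree of~\eqref{decomp} on which $F$ acts freely. Every indecomposable subgroup of $L$ fixes a vertex of this tree. Therefore the $L$-conjugates of $B_1,\ldots,B_p$ are precisely the maximal indecomposable subgroups of $L$ without fixed points in~$\Omega$. It follows that $A_1$ permutes these $p$ conjugacy classes, so $B_1$ is normalised by some $t\in A_1\setminus L$.

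Put $Q_n=\langle B_1,t^n\rangle$ and $Q=Q_1$; then $[Q:Q_n]=n$. A cocycle on $Q_n$ is determined by its restriction to $B_1$ and its value at~$t^n$. By~\eqref{mult},
\[
  n\,\beta(Q,\Omega)=\beta(Q_n,\Omega)\le\dim Z(B_1,\Omega)\quad\text{for all }n.
\]
So $\beta(Q,\Omega)=0$, as in L\"uck's argument for mapping tori, and (a) holds.

\smallskip

\emph{Case $p=0$.} A nontrivial element of $L$ fixes at most one point. Hence $\Omega$ is the union of $\Omega_0=\bigsqcup_\lambda L/L_{\omega_\lambda}$ and of free $L$-orbits. By~\eqref{decomp}, $L$ acts on a tree with vertex set $L\sqcup\Omega_0$, freely on the edges. So the augmentation kernel of $L\sqcup\Omega_0$ is a free $\Q L$-module. Adding a free orbit to a nonempty $L$-set adds a free summand to its augmentation kernel. Comparing both $\Omega$ and $L\sqcup\Omega_0$ with $L\sqcup\Omega$, we find that $\varDelta$ is projective over~$\Q L$.

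Tensoring the exact sequence $0\to\Q[A_1/L]\to\Q[A_1/L]\to\Q\to0$ with $\varDelta$ over $\Q$ now gives a projective $\Q A_1$-resolution of $\varDelta$ of length one. Furthermore, Ore localisation is flat, so $\Tor_1^{\Q A_1}(\sD_{A_1},\varDelta)$ is a localisation of $\Tor_1^{\Q L}(\sD_L,\varDelta)=0$. Since $\sD$ is free over $\sD_{A_1}$, statement (b) holds with $A_1$ in place of~$W$. It then holds for $W$ by transfer.
\end{proof}

\begin{remark}
The construction of $X''$ also explains~\eqref{rankgrad}, for which we claim no novelty. Take $W=A$ and $\Omega=A$, so that $r=\bt_1(A)+1$. The group $H_n=\phi^{-1}(n\Z)$ acts freely on the connected graph $H_nX''$, whence
$\rank H_n-1\le[A:H_n]\,\bt_1(A)+s$. On the other hand, $\rank H-1\ge\bt_1(H)$ for every infinite group~$H$.
\end{remark}

\section{A formula for the first $L^2$-Betti number of a Coxeter group}\label{secmain}
Let $W$ be an infinite Coxeter group with nerve~$\sK$. A family $\sP$ of non-faces, possibly empty, is \emph{thin} if any two distinct members intersect in a face of~$\sK$. Let $\sK[\sP]$ be the complex obtained from $\sK$ by adding the full simplex on each member of~$\sP$. For $S\subset[m]$ put
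\[
  \sP_S=\{J\cap S\colon J\in\sP,\;J\cap S\notin\sK\},\qquad
  \chi(S,\sP)=\chi(S)-\sum_{J\in\sP_S}\chi(J).
\]

\begin{definition}
A thin family $\sP$ is \emph{admissible} if every subset $S\subset[m]$ with $S\notin\sK[\sP]$ satisfies
\begin{itemize}
\item[(A1)] $\chi(S,\sP)<0$;
\item[(A2)] $H_i(\sK[\sP]_S)=0$ for $i\ge2$.
\end{itemize}
\end{definition}

The family $\{[m]\}$ is always admissible.

\begin{theorem}\label{main}
Let $W$ be an infinite Coxeter group, and let $\chi$ be given by~\eqref{chi}.
\begin{itemize}
\item[(a)] We have
\[
  \bt_1(W)=\max_{\sP\text{ admissible}}\;\sum_{J\in\sP}\chi(J)-\chi([m]).
\]
\item[(b)] Let $\sP_0$ consist of the maximal non-faces $J$ with $\bt_1(W_J)=0$. Then $\sP_0$ is admissible and attains the maximum. It is the finest admissible family: each of its members lies in a member of any other one.
\item[(c)] $\bt_i(W)=\sum_{J\in\sP_0}\bt_i(W_J)$ for $i\ge2$.
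\item[(d)] If $W$ is right-angled, then every thin family satisfying {\rm(A1)} is admissible.
\end{itemize}
\end{theorem}

The proof compares admissibility with a homological condition. For a right $\Q W$-module $M$, put $M_I=M\otimes_{\Q W_I}\Q$. The Davis complex of $W_S$ gives a chain complex
\[
  C(S;M)=\bigoplus_{I\subset I'\in\sK_S}M_I
\]
which computes $H_*(W_S;M)$. For a thin family $\sP$, let $H_*(S,\sP;M)$ be the homology of the mapping cone of
\begin{equation}\label{conemap}
  \bigoplus_{J\in\sP_S}C(J;M)\longrightarrow C(S;M).
\end{equation}
This homology vanishes in positive degrees if $S\in\sK[\sP]$: either $W_S$ is finite and $\sP_S$ is empty, or $\sP_S=\{S\}$.

Let $S$ be a non-face, and put $\beta(S)=\dim H_1(S,\sP;\sD)$. Infinite groups have no $\sD$-homology in degree zero, so $\beta(S)$ is the dimension of the cokernel of $\bigoplus_{J\in\sP_S}H_1(W_J;\sD)\to H_1(W_S;\sD)$. Thus $\beta(S)=0$ means that a cocycle on $W_S$ has a fixed point as soon as every $W_J$ with $J\in\sP_S$ has one. We also have
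\begin{equation}\label{euler}
  \chi(S,\sP)=-\beta(S)+\sum_{i\ge2}(-1)^i\dim H_i(S,\sP;\sD).
\end{equation}

\begin{lemma}\label{links}
Let $\sP$ be a thin family and $S\subset[m]$.
\begin{itemize}
\item[(a)] $H_i(S,\sP;E)\cong E\otimes\widetilde H_{i-1}(\sK[\sP]_S)$ for the module $E$ of Proposition~\ref{props}~(d).
\item[(b)] If $\sP$ satisfies {\rm(A2)}, then $H_i(S,\sP;M)=0$ for $i\ge3$ and all~$M$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\sK[\sP]_S=\sK_S[\sP_S]$, we may assume that $S=[m]$. Filter both sides of~\eqref{conemap} by~$|I|$. The graded piece of the mapping cone corresponding to $I\in\sK$ is the tensor product of $M_I$ with the cone of the map of augmented chain complexes
\[
  \bigoplus_{J\in\sP,\,J\supset I}\widetilde C_{*-1}(\lk_{\sK_J}I)\longrightarrow\widetilde C_{*-1}(\lk_\sK I).
\]
Let $\sigma_J$ be the full simplex on the nonempty set $J\setminus I$. A non-face lies in at most one member of $\sP$, so there is an exact sequence
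\begin{equation}\label{ses}
  0\to\bigoplus_J\widetilde C(\lk_{\sK_J}I)\to\widetilde C(\lk_\sK I)\oplus\bigoplus_J\widetilde C(\sigma_J)\to\widetilde C(\lk_{\sK[\sP]}I)\to0.
\end{equation}
Hence the graded piece has homology $M_I\otimes\widetilde H_{*-1}(\lk_{\sK[\sP]}I)$. For $M=E$ only $I=\varnothing$ contributes, which proves~(a).

Suppose that no full subcomplex of a complex $\mathcal N$ has homology in degrees $\ge2$. The link of a vertex $v$ has the same property, by the exact sequences
\[
  H_{i+1}(\mathcal N_{T\cup\{v\}})\to H_i((\lk_{\mathcal N}v)_T)\to H_i(\mathcal N_T),\qquad v\notin T,\quad i\ge2.
\]
By induction, so does the link of every face. Taking $\mathcal N=\sK[\sP]$ proves~(b).
\end{proof}

The next lemma is the main step. It shows that a subgroup $Q$ as in Theorem~\ref{dichotomy}~(a) can be replaced by a parabolic one.

\begin{lemma}\label{key}
Let $\sP$ be a thin family and $S\notin\sK[\sP]$. Suppose that $\beta(T)>0$ for every $T\subset S$ with $T\notin\sK[\sP]$, including $T=S$. Then $H_i(S,\sP;\sD)=0$ and $H_i(\sK[\sP]_S)=0$ for $i\ge2$. In particular, $\chi(S,\sP)=-\beta(S)<0$.
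\end{lemma}

\begin{proof}
Replacing $W$ by $W_S$ does not change $L^2$-dimensions, so we assume that $S=[m]$. Put
\[
  \Omega=W\sqcup\bigsqcup_{J\in\sP}W/W_J,\qquad\varDelta=\Ker(\Q\Omega\to\Q).
\]
The free orbit does not affect homology in degrees $\ge2$, and therefore
\[
  H_i([m],\sP;M)\cong\Tor_{i-1}^{\Q W}(M,\varDelta)\quad\text{for }i\ge2.
\]
In view of Lemma~\ref{links}~(a), it is enough to establish alternative (b) of Theorem~\ref{dichotomy}.

\smallskip

\emph{The theorem applies to $\Omega$.} Let $U$ be a non-face contained in $J\in\sP$. We claim that $U^\perp\subset J$. Otherwise take $v\in U^\perp\setminus J$ and put $T=U\cup\{v\}$. Then $T\notin\sK[\sP]$ because $\sP$ is thin. On the other hand, $U\in\sP_T$ and $W_U$ is normal in $W_T$. So $\beta(T)=0$ by Lemma~\ref{fixed}, contrary to the assumption.

Now suppose that two points of $\Omega$ have infinite common stabiliser. After a translation they are $W_J$ and $wW_{J'}$, where $J,J'\in\sP$ and $w$ is shortest in $W_JwW_{J'}$. Proposition~\ref{props}~(b) gives a non-face $U\subset J\cap J'$ with $w\in W_{U^\perp}$. Hence $J=J'$ and $w\in W_J$, so the two points coincide.

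\smallskip

\emph{Alternative (a) is impossible.} Let $Q$ be as in Theorem~\ref{dichotomy}~(a). After conjugation, $\Pc(Q)=W_T$ for some~$T$. Since $Q$ is infinite and fixes no point of $\Omega$, we have $T\notin\sK[\sP]$. We obtain a contradiction by showing that $\beta(T)=0$.

Take a cocycle on $W_T$ for which each $W_J$ with $J\in\sP_T$ has a fixed point. By Proposition~\ref{props}~(b) and Lemma~\ref{fixed}, every infinite group of the form $W_T\cap\Stab(\omega)$ has a fixed point. In particular, so does every~$Q_\omega$. As $\beta(Q,\Omega)=0$, the group $Q$ fixes a point $a\in\sD$.

Let $e$ be an edge on the axis of an element of $Q$, in one of the trees of Proposition~\ref{props}~(c). Then $R_e\subset W_T$, and we claim that $R_e$ fixes~$a$. If the stabiliser of $e$ in $Q$ is nontrivial, then $R_e$ centralises an infinite group fixing $a$, and Lemma~\ref{fixed} applies.

Suppose that this stabiliser is trivial. Contract all edges outside the orbit~$Qe$. We get a $Q$-tree with trivial edge stabilisers in which $Q$ fixes no vertex. The group $Q$ is indecomposable by~\eqref{freeprod}, so some $Q_\omega$ fixes no vertex either. Since the edge stabilisers are trivial, $Q_\omega$ contains a hyperbolic element~$h$. Conjugating $h$ in $Q$ and moving $\omega$ accordingly, we may assume that $e$ lies on the axis of $h$, both in the contracted and in the original tree. By Proposition~\ref{props}~(c),
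\[
  R_e\subset\Pc(\langle h\rangle)\subset W_T\cap\Stab(\omega).
\]
The group on the right has a fixed point. This point is $a$, because $a$ is the only fixed point of~$h$. The claim follows.

The groups $R_e$ generate a subgroup of finite index in~$W_T$. So $W_T$ fixes $a$, and $\beta(T)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that a thin family $\sP$ is admissible if and only if
\begin{equation}\label{flex}
  \beta(S)>0\quad\text{for all }S\notin\sK[\sP].
\end{equation}
If~\eqref{flex} holds, then $\sP$ is admissible by Lemma~\ref{key}. Conversely, if $\sP$ is admissible, then Lemma~\ref{links}~(b) and~\eqref{euler} give $\beta(S)\ge-\chi(S,\sP)>0$.

It follows from Lemma~\ref{key} that every admissible family satisfies
\begin{equation}\label{vanish}
  H_i([m],\sP;\sD)=0\ \text{ for }i\ge2,\qquad
  -\chi([m],\sP)=\beta([m])\le\bt_1(W).
\end{equation}
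(For $\sP=\{[m]\}$ this is trivial.)

Now consider $\sP_0$. Suppose that $J,J'\in\sP_0$ intersect in a non-face. For any cocycle on $W_{J\cup J'}$, the groups $W_J$ and $W_{J'}$ have fixed points, and these coincide by Lemma~\ref{fixed}. So $\bt_1(W_{J\cup J'})=0$, and $J=J'$ by maximality. Thus $\sP_0$ is thin.

Next let $S$ be a non-face with $\beta(S)=0$ with respect to~$\sP_0$. Let $S'$ be the union of $S$ and of all $J\in\sP_0$ with $J\cap S\notin\sK$. For any cocycle on $W_{S'}$, each of these groups $W_J$ has a fixed point. Hence so does $W_S$, and all these points coincide by Lemma~\ref{fixed}. So $\bt_1(W_{S'})=0$, and $S$ lies in a member of~$\sP_0$. This proves~\eqref{flex} for $\sP_0$, which is therefore admissible.

Since $H_1(W_J;\sD)=0$ for $J\in\sP_0$, the inequality in~\eqref{vanish} is an equality for~$\sP_0$. This proves~(a). If $\sP$ is any admissible family and $J\in\sP_0$, then $\beta(J)\le\bt_1(W_J)=0$. So $J\in\sK[\sP]$ by~\eqref{flex}, which completes the proof of~(b). Statement (c) follows from~\eqref{vanish} and the exact sequence of the mapping cone.

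It remains to prove~(d). Here $\sK$ is flag. We assume (A1) and prove~\eqref{flex} by induction on~$|S|$. The induction hypothesis and Lemma~\ref{key} give $H_i(T,\sP;\sD)=0$ for $i\ge2$ and all proper subsets $T\subset S$. Choose $v\in S$ which is not adjacent to some other vertex of $S$, and put
\[
  S_0=S\cap\{v\}^\perp,\qquad S_1=S\setminus\{v\},\qquad S_2=S_0\cup\{v\}.
\]
These are proper subsets of~$S$. We have $\sK_S=\sK_{S_1}\cup_{\sK_{S_0}}\sK_{S_2}$, and each $\sK_{J\cap S}$ decomposes in the same way. Including in~\eqref{conemap} the intersections which are faces does not change the homology in degrees $\ge2$. So for $i\ge3$ there is a Mayer--Vietoris sequence
\[
  H_i(S_1,\sP;\sD)\oplus H_i(S_2,\sP;\sD)\to H_i(S,\sP;\sD)\to H_{i-1}(S_0,\sP;\sD),
\]
whose outer terms vanish. Then~\eqref{euler} gives $\beta(S)\ge-\chi(S,\sP)>0$.
\end{proof}

When $\dim\sK\le1$, Theorem~\ref{main} gives all $L^2$-Betti numbers of $W$, since the only remaining one is $\bt_2(W)=\chi([m])+\bt_1(W)$.

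\begin{remark}
One can find $\sP_0$ without listing the admissible families. Start with the empty family. While (A1) or (A2) fails, choose a minimal set $S\notin\sK[\sP]$ for which one of them fails. Add $S$ to the family, and merge members which intersect in a non-face until the family is thin. By Lemma~\ref{key} and~\eqref{flex}, the chosen set has $\beta(S)=0$. As in the proof above, all members then have $\bt_1=0$ after each step. The process ends with an admissible family, which must be~$\sP_0$.
\end{remark}

\begin{example}\

\textbf{1.} Let $W=\racg_\sK$, where $\sK$ is a $5$-cycle. The family $\sP_0$ consists of the five triples of consecutive vertices, each with $\chi=0$. So $\bt_1(W)=-\chi([5])=\frac14$. This agrees with the fact that $\racg'_\sK$ is a surface group of genus $5$ and index~$32$.

\textbf{2.} Let $W=\racg_\sK$, where $\sK$ consists of two complete bipartite graphs $K_{3,3}$ with a common edge. The family $\sP_0$ consists of the two copies of $K_{3,3}$, each with $\chi=\frac14$, and of sets with $\chi=0$. So $\bt_1(W)=\frac14+\frac14-\frac14=\frac14$. If the common edge is deleted, the two halves still have $\bt_1=0$, but now they meet in a non-face. They are merged, and $\bt_1(W)$ becomes zero.

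\textbf{3.} Condition (A2) is needed in general. Let $W$ be the reflection group of a noncompact simplex of finite volume in hyperbolic $6$-space, and let $\sP$ correspond to the ideal vertices. Then $\sK[\sP]$ is the boundary of a $6$-simplex, and (A1) holds by the Gauss--Bonnet formula. However, $\bt_1(W)=0$.
\end{example}

\section{Virtual fibring of Coxeter groups}\label{secfibre}

\begin{theorem}\label{fibring}
An infinite Coxeter group virtually fibres if and only if $\{[m]\}$ is its only admissible family.
\end{theorem}

\begin{proof}
By Theorem~\ref{kielak}~(a), $W$ virtually fibres if and only if $\sP_0=\{[m]\}$. Now apply Theorem~\ref{main}~(b).
\end{proof}

Statement (b) below was conjectured by Davis and Okun~\cite[\S11]{da-ok01}, who proved it in genus zero.

\begin{corollary}\
\begin{itemize}
\item[(a)] Let $W$ be a Coxeter group with nerve~$\sK$. Suppose that, for some $d\ge2$, the space $H_d(\sK)$ is not spanned by classes coming from proper full subcomplexes. Then $W$ virtually fibres.
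\item[(b)] Let $\sK$ be a flag triangulation of a closed orientable surface of genus~$g$. Then $\bt_2(\racg_\sK)=g$, and all other $L^2$-Betti numbers of $\racg_\sK$ vanish.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\sP\ne\{[m]\}$ be admissible. Then (A2) and the sequence~\eqref{ses} with $I=\varnothing$ show that $\bigoplus_{J\in\sP}H_d(\sK_J)\to H_d(\sK)$ is onto. So there is no such family, and (a) follows.

In (b) we get $\bt_1=0$ from~(a). The Davis complex is an infinite three-dimensional pseudomanifold. The coefficients of a $3$-cycle in it have constant absolute value, so $\bt_3=0$. Finally, the face numbers of $\sK$ satisfy $3f_2=2f_1$ and $f_0-f_1+f_2=2-2g$. Hence $\bt_2=1-\frac12f_0+\frac14f_1-\frac18f_2=g$.
\end{proof}

The next result is an analogue of the theorem of Lov\'asz and Yemini~\cite{lo-ye82} that $6$-connected graphs are generically rigid in the plane. The counting argument and the example are adapted from theirs.

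\begin{theorem}
If $\sK$ is an $8$-connected graph without triangles, then $\racg_\sK$ virtually fibres. This is false for $7$-connected graphs.
\end{theorem}

\begin{proof}
Suppose that $\sP_0\ne\{[m]\}$, and let $\sQ$ consist of those $J\in\sP_0$ with $\chi(J)>0$. Such a set spans at least $2|J|-3$ edges, so $|J|\ge6$ by Mantel's theorem. Let $d(v)$ be the degree of a vertex $v$, and $d_J(v)$ its degree in~$\sK_J$. Then $8\chi(J)=8+\sum_{v\in J}(d_J(v)-4)$. Condition (A1) for $S=[m]$ gives
\begin{equation}\label{kappa}
  \sum_v\kappa(v)<8|\sQ|,\qquad\text{where}\quad
  \kappa(v)=d(v)-4-\sum_{J\in\sQ,\,J\ni v}(d_J(v)-4).
\end{equation}
Call $v\in J$ a \emph{boundary vertex} of $J$ if it has a neighbour outside~$J$. Let $n(v)$ be the number of members of $\sQ$ having $v$ as a boundary vertex. The set $N$ of neighbours of $v$ spans no edges.

If $N$ lies in a member $J_0$ of $\sP_0$, then $v\in J_0$ by Lemma~\ref{fixed} and maximality. Every other member contains at most one point of~$N$. Hence $\kappa(v)\ge3n(v)$.

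Otherwise (A1) applies to $S=N$ and gives $\sum_{J\in\sQ,\,J\ni v}(d_J(v)-2)\le d(v)-3$. Hence $\kappa(v)\ge2n(v)-1$. In this case we also have $\kappa(v)=d(v)-4>0$ when $n(v)=0$. When $n(v)=1$ we have $\kappa(v)=d(v)-d_J(v)$, which is at least $2$ if $|J|\le7$.

So $\kappa(v)\ge0$ for all~$v$. Divide $\kappa(v)$ equally among the $n(v)$ members having $v$ as a boundary vertex. Each such member $J$ receives at least $1$, and at least $\frac32$ if $|J|\le7$. The boundary vertices of $J$ either exhaust $J$ or separate the graph, so there are at least $\min(8,|J|)$ of them. Thus every $J\in\sQ$ receives at least $8$ in total, contradicting~\eqref{kappa}.

For the second statement, replace each of the $14$ vertices of $K_{7,7}$ by a copy of $K_{7,7}$, attaching the seven original edges to distinct vertices of the copy. The resulting graph has no triangles. Deleting six vertices leaves every copy connected and destroys at most six original edges, so the graph is $7$-connected. Choose a coboundary on the subgroup generated by each copy; these choices form a module of dimension~$14$. The cocycles on $\Z_2\times\Z_2$ have dimension $\frac34$, and those on each factor have dimension~$\frac12$. So each of the $49$ original edges imposes a condition of dimension at most~$\frac14$. Hence $\bt_1\ge14-\frac{49}4-1>0$.
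\end{proof}

\section{Generalisation to graph products}\label{secgp}

\begin{definition}
Let $\sK$ be a flag complex on $[m]$, and let $\mb G=(G_1,\ldots,G_m)$ be nontrivial groups. The \emph{graph product} $\mb G^\sK$ is obtained from $G_1\star\cdots\star G_m$ by making $G_i$ and $G_j$ commute for every edge $\{i,j\}$ of~$\sK$. We write $N_i$ for the subgroup generated by the groups $G_j$ with $j$ adjacent to~$i$.
\end{definition}

\begin{theorem}\label{gp}
Let $\mb G^\sK$ be an infinite graph product.
\begin{itemize}
\item[(a)] If all $G_i$ are finite, then Theorems~\ref{main} and~\ref{fibring} hold for $W=\mb G^\sK$, with
\[
  \chi(S)=\sum_{I\in\sK_S}\,\prod_{i\in I}\Bigl(\frac1{|G_i|}-1\Bigr).
\]
Admissibility of a thin family is equivalent to {\rm(A1)} alone.
\item[(b)] In general, let $W$ be obtained by replacing each infinite $G_i$ by $\Z_2\star\Z_2$. Then
\[
  \bt_1(\mb G^\sK)=\bt_1(W)+\sum_{i\colon|N_i|<\infty}\frac{\bt_1(G_i)}{|N_i|}.
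\]
\end{itemize}
\end{theorem}

The group $W$ in (b) is a graph product of finite groups, over the graph in which the corresponding vertices are doubled. So $\bt_1(W)$ is given by~(a).

\begin{proof}
For any vertex groups, the polyhedral product $(\cone\mb G,\mb G)^\sK$ is aspherical with fundamental group $\Ker(\mb G^\sK\to\prod G_i)$, see~\cite[Theorem~3.2]{pa-ve16}. Its universal cover $\Sigma$ has cubes $[I,I']$ as in Section~\ref{secprelim}, with stabilisers $\mb G^I=\prod_{i\in I}G_i$.

\smallskip

(a) Let $W_S$ be generated by the $G_i$ with $i\in S$. The nerve of $W$ is the flag complex $\sK$, and~\eqref{chi} takes the stated form. Parabolic closures exist, and each subgroup has the same parabolic closure as one of its finitely generated subgroups~\cite[\S3]{an-mi15}. The proofs in Section~\ref{secmain} therefore apply without change once we verify the four statements of Proposition~\ref{props}.

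The pair $(\cone G_i,G_i)$ is homotopy equivalent to a segment with $|G_i|$ integer points. So $(\cone\mb G,\mb G)^\sK$ is homotopy equivalent to a retract of $(\R,\Z)^\sK$, the classifying space for the commutator subgroup of the right-angled Artin group $\raag_\sK$, cf.~\cite{pa-ve19}. Thus $\Ker(W\to\prod G_i)$ embeds in $\raag_\sK$, and is virtually RFRS by~\cite{agol08}. We choose $A$ inside this kernel.

If $w$ has minimal syllable length in $W_SwW_J$, then the normal form theorem gives $W_S\cap wW_Jw^{-1}=W_U$. Here $U$ consists of the vertices of $S\cap J$ adjacent to all vertices occurring in $w$; see the proof of~\cite[Proposition~3.4]{an-mi15}. For $E$ we take the tensor product of the augmentation ideals of the algebras~$\Q G_i$.

It remains to construct the trees. Let $T_v$ be the Bass--Serre tree of
\begin{equation}\label{amalgam}
  W=W_{[m]\setminus\{v\}}\star_{N_v}(N_v\times G_v).
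\end{equation}
To an edge $e=wN_v$ assign $R_e=wG_vw^{-1}$, which centralises the stabiliser of~$e$. Let $Q\subset A$; after conjugation, $\Pc(Q)=W_S$. The edges $wN_v$ with $w\in W_S$ form a $W_S$-invariant subtree. It contains the axes of elements of $Q$, so the corresponding groups $R_e$ lie in~$W_S$.

Let $v\in S$. A subgroup of $Q$ fixing a vertex of this subtree lies in a conjugate of $W_{S\setminus\{v\}}$, because it maps trivially to~$G_v$. So a finitely generated subgroup of $Q$ with parabolic closure $W_S$ fixes no vertex, and contains an element which is hyperbolic on~$T_v$. By a theorem of Clay and Uyanik~\cite{cl-uy18}, a group which has a hyperbolic element on each of finitely many trees has an element which is hyperbolic on all of them. Let $g\in Q$ be hyperbolic on all $T_v$ with $v\in S$.

After conjugation in $W_S$ we have $g=s_1\cdots s_n$, with $s_k\in G_{v_k}$, $v_k\in S$, and $n$ as small as possible. Every $v\in S$ occurs among the~$v_k$. It occurs at least twice, since $g$ maps trivially to~$G_v$. By minimality, no two cyclically consecutive letters from $G_v$ are separated by a word representing an element of~$N_v$. So the path traced in $T_v$ by the periodic word does not backtrack, and it is the axis of~$g$. Put $w_k=s_1\cdots s_{k-1}$. Then the edge $w_kN_{v_k}$ lies on an axis of $g$, and its group is $w_kG_{v_k}w_k^{-1}$. By induction on $k$, these groups generate a subgroup containing every $G_{v_k}$. Hence they generate~$W_S$.

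\smallskip

(b) Suppose that $G_i$ is infinite and $N_i$ is finite. The Mayer--Vietoris sequence of the splitting~\eqref{amalgam} of $\mb G^\sK$ shows that $\bt_1(\mb G^\sK)$ is the sum of $\bt_1(G_i)/|N_i|$ and of the number obtained after replacing $G_i$ by $\Z_2\star\Z_2$. We may therefore assume that all such replacements have been made, and must prove that $\bt_1(\mb G^\sK)=\bt_1(W)$.

Put $\sU=\sU(\mb G^\sK)$. For every $i$, the image of $H_1(G_i;\sU)$ in $H_1(\mb G^\sK;\sU)$ now has dimension zero. Indeed, either $\bt_1(G_i)=0$, or $G_i$ lies in the product $G_i\times N_i$ of two infinite groups, which has $\bt_1=0$. The same holds for the image of $H_1(\mb G^I;\sU)$ with $I\in\sK$: either $\bt_1(\mb G^I)=0$, or some $G_i$ has finite index in~$\mb G^I$. The spectral sequence of the action on $\Sigma$ then gives
\[
  \bt_1(\mb G^\sK)=\dim H_1\bigl(\sU\otimes_{\Q\mb G^\sK}C_*(\Sigma)\bigr).
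\]
The cubes with infinite stabilisers contribute a subcomplex whose terms have dimension zero. The quotient of $C_*(\Sigma)$ by these cubes is induced from a chain complex over the subgroup generated by the finite~$G_i$. That complex depends only on $\sK$ and on the finite vertex groups, and induction preserves dimensions. So the result does not change when the remaining infinite $G_i$ are replaced by $\Z_2\star\Z_2$.
\end{proof}

\end{document}
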